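\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage{algorithm}
\usepackage{algorithmic}

\newenvironment{thma}[1]{\begin{trivlist}\item[\hskip\labelsep{\bfseries Theorem #1.}]\itshape}{\end{trivlist}}

\newcommand{\gp}[1]{{\left\langle #1 \right\rangle}}
\def\MN{{\mathbb{N}}}
\def\MZ{{\mathbb{Z}}}
\def\MC{{\mathbb{C}}}
\def\MF{{\mathbb{F}}}
\def\MP{{\mathbf{MP}}}
\def\LS{{\mathbf{LS}}}
\def\cP{{\mathsf{P}}}
\def\NP{{\mathsf{NP}}}
\def\coNP{{\mathsf{coNP}}}
\def\BPP{{\mathsf{BPP}}}
\def\Ppoly{{\mathsf{P/poly}}}
\DeclareMathOperator{\ncl}{ncl}
\DeclareMathOperator{\UT}{UT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The membership problem in solvable groups]{The membership problem in solvable groups:\\ polynomial time and polynomial growth}
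\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that subgroup membership is decidable in deterministic polynomial time
in every finitely generated metabelian group and, more generally, in every finitely generated
extension of an abelian group by a virtually nilpotent group.
The main tool is a polynomial time algorithm for linear systems over integral group rings of nilpotent groups.
No other solvable quotient has this property:
unless $\NP\subseteq\Ppoly$, a finitely generated solvable group $Q$ is virtually nilpotent
if and only if membership in $\MZ\wr Q$ is decidable in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}

Three classical decision problems have fast solutions in the free solvable group $S_{r,d}$
of rank $r$ and derived length $d$.
Building on \cite{MRUV}, Ushakov \cite{Ushakov} gave deterministic and Monte Carlo algorithms
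of low polynomial degree for the word, power and conjugacy problems.
The word and power problems concern membership in the trivial subgroup and in cyclic subgroups,
and it is natural to ask about arbitrary finitely generated subgroups.
For $d\ge3$ there is no general algorithm, by a theorem of Umirbaev \cite{Umirbaev}.
On the other hand, Romanovskii proved that membership is decidable in all finitely generated metabelian
groups \cite{Rom74}, and then in all finitely generated abelian-by-nilpotent groups \cite{Rom80}.
To our knowledge, no polynomial bound was known for either class.
See \cite{Lohrey} for a survey of membership problems.

For nilpotent groups membership is decidable in polynomial time \cite{MMNV}.
An abelian normal subgroup with nilpotent quotient $Q$ brings in linear algebra over the ring $\MZ Q$.
Baumslag, Cannonito and Miller \cite{BCM} showed that this linear algebra is effective, even for
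polycyclic $Q$, and Madlener and Reinert \cite{MR} developed Gr\"obner bases for it.
The polynomial bounds that we know of concern commutative rings.
Aschenbrenner \cite{Asch} bounded the degrees of solutions of linear systems
over $\MZ[x_1,\ldots,x_k]$, and his bounds are polynomial for fixed $k$.
Recently Miasnikov and Ushakov \cite{MU} gave polynomial time algorithms for linear systems, kernels and
submodule membership over polynomial rings in a fixed number of variables, as part of a quantum algorithm for conjugacy
in metabelian groups.
Subgroup membership needs more than this. Even in the metabelian case
one has to intersect a module with a free module over $\MZ P$, where the subgroup $P\le Q$ depends on the input.
In general $\MZ Q$ is also noncommutative, so that determinants are not available.
Our results are the following.

\begin{thma}{\ref{th:LS}}
Let $Q$ be a finitely generated virtually nilpotent group.
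Systems of linear equations over $\MZ Q$ can be solved, and generators for
the solutions of homogeneous systems can be found, in deterministic polynomial time.
\end{thma}

\begin{thma}{\ref{th:MP}}
Let $G$ be a finitely generated group with an abelian normal subgroup $A$ such that $G/A$ is
virtually nilpotent. Then the membership problem in $G$ is decidable in deterministic polynomial time.
\end{thma}

This covers all finitely generated metabelian groups, and all groups $F/[N,N]$ with $F$ free of finite rank and $F/N$ virtually
nilpotent. The subgroup is part of the input. So can be the defining relations of the group, provided that the number of
generators and the nilpotency class of $G/A$ are bounded (Theorem \ref{th:uniform}).

Among solvable groups, the class of quotients in Theorem \ref{th:MP} cannot be enlarged.

\begin{thma}{\ref{th:hard}}
Let $Q$ be a finitely generated solvable group which is not virtually nilpotent.
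Then the membership problem in $\MZ\wr Q$ is $\coNP$-hard under polynomial time reductions with
polynomial advice. No advice is needed if $Q$ is virtually nilpotent-by-abelian, in particular
if $Q$ is polycyclic, metabelian or linear.
\end{thma}

The two theorems together give a computational counterpart of the Milnor--Wolf theorem \cite{Milnor,Wolf}.

\begin{thma}{\ref{th:dichotomy}}
Assume $\NP\not\subseteq\Ppoly$. For a finitely generated solvable group $Q$ the following are equivalent:
\begin{itemize}
\item[(a)] $Q$ is virtually nilpotent, that is, has polynomial growth;
\item[(b)] every finitely generated extension of an abelian group by $Q$ has membership problem in $\cP$;
\item[(c)] the membership problem in $\MZ\wr Q$ is in $\BPP$.
\end{itemize}
\end{thma}

The assumption holds unless the polynomial hierarchy collapses \cite{KL}.
For the subset sum problem in polycyclic groups, a dichotomy with the same dividing line
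is due to Nikolaev and Ushakov \cite{NU}.

\subsection{Algorithmic problems}

Let $G$ be a group with a fixed finite generating set. All modules in this paper are left modules.
We study two problems.

\medskip
\noindent{\bf The membership problem ($\MP$) in $G$:}
given words $w,h_1,\ldots,h_k$, decide whether $w\in\gp{h_1,\ldots,h_k}$.

\medskip
\noindent{\bf The linear systems problem ($\LS$) over $\MZ G$:}
given the matrix of a module homomorphism $\varphi:(\MZ G)^m\to(\MZ G)^k$ and a vector $w\in(\MZ G)^k$,
compute generators of $\ker\varphi$, and find $x$ with $\varphi(x)=w$ or report that there is none.

\medskip
\noindent The numbers $k$ and $m$ are not bounded.
We write $[x,y]=x^{-1}y^{-1}xy$, and longer commutators are left-normed.

\subsection{Abelian extensions: tools and techniques}
\label{se:tools}

We regard the wreath product $\MZ^r\wr Q$ as the semidirect product $(\MZ Q)^r\rtimes Q$.
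Conjugation by an element with image $g\in Q$ acts on the \emph{base} $(\MZ Q)^r$ as left multiplication by $g$.
We use the following classical results.
\begin{itemize}
\item (Magnus \cite{Magnus}.) If $F$ is free of rank $r$ and $N\trianglelefteq F$, then $F/[N,N]$ embeds in
$\MZ^r\wr(F/N)$, compatibly with the projections to $F/N$.
\item (Hall \cite{Hall}.) The integral group ring of a polycyclic group is Noetherian.
In a finitely generated abelian-by-polycyclic group every normal subgroup is the normal closure of a finite set.
\item (See \cite{Segal}.) A finitely generated virtually nilpotent group has a torsion-free nilpotent subgroup of
finite index, and a finitely generated torsion-free nilpotent group embeds in a unitriangular group $\UT_\nu(\MZ)$.
Polycyclic groups and solvable linear groups are virtually nilpotent-by-abelian.
\item (Kannan and Bachem \cite{KB}.) The problem $\LS$ over $\MZ$ is solvable in polynomial time.
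\end{itemize}

Like Hall and Baumslag--Cannonito--Miller, we build the group ring by adjoining one element $t$ at a time.
A linear system over the larger ring is an infinite banded system over the smaller one, and it can be truncated as soon as
a certain ascending chain of modules stabilizes. Noetherianity gives no useful bound on the length of this chain.
We obtain a polynomial bound from a finite list of additive invariants of modules, which we call a \emph{scale}.
The algorithm and the scale are constructed by a simultaneous induction.
The invariants are length functions in the sense of Northcott and Reufel \cite{NR}, and new ones arise from old ones
as algebraic entropies, cf.\ \cite{SVV}. The chains are analogues of Wong sequences of matrix pencils \cite{Wong}.
We prove everything that we need about these notions.

\subsection{Computational model and data representation}
\label{se:model}

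In Sections \ref{se:subgroups}--\ref{se:MP} we fix $\nu$ and put $\Gamma=\UT_\nu(\MZ)$.
Unless a particular group is specified, polynomial bounds depend only on $\nu$.

The \emph{size} of $g\in\Gamma$ is the largest absolute value of its entries. In other words, the entries are written in
\emph{unary}. Since a product of $\nu$ strictly upper triangular matrices is zero,
\begin{equation}\label{eq:growth}
\text{a product $g_1^{\pm1}\cdots g_p^{\pm1}$ with all $g_i$ of size at most $s$ has size at most $(2ps)^{C}$}
\end{equation}
for a constant $C$. An element of $\MZ\Gamma$ is a list of group elements with coefficients written in \emph{binary}.
Subgroups and submodules are given by lists of generators, and a presentation of a module is a matrix.
The size of such an object is the total length of its description, and we always take it to be at least $2$.
For an abstract finitely generated group we use words in place of matrices.

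\section{Subgroups of unitriangular groups}
\label{se:subgroups}

Let $h=\nu(\nu-1)/2$. Order the $h$ positions above the diagonal by decreasing distance from the diagonal.
Let $Z_i\le\Gamma$ consist of the matrices whose nonzero off-diagonal entries lie in the first $i$ positions. Then
$$
1=Z_0<Z_1<\cdots<Z_h=\Gamma,\qquad [\Gamma,Z_i]\le Z_{i-1}.
$$
The entry in position $i$ is a homomorphism $\zeta_i:Z_i\to\MZ$ with kernel $Z_{i-1}$.
Fix $z_i\in Z_i$ with $\zeta_i(z_i)=1$.

A \emph{standard sequence} for $P\le\Gamma$ consists of elements $b_i\in P\cap Z_i$, $1\le i\le h$, such that
$e_i=\zeta_i(b_i)$ is the nonnegative generator of $\zeta_i(P\cap Z_i)$, and $b_i=1$ if $e_i=0$.
Thus $P\cap Z_i=\gp{b_1,\ldots,b_i}$. The next lemma is of a familiar kind, cf.\ \cite{MMNV}.
We give a proof because the $b_i$ are needed as short \emph{words} in the given generators.

\begin{lemma}\label{le:standard}
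Given generators of $P\le\Gamma$, the following can be done in polynomial time.
\begin{itemize}
\item[(a)] Compute words in these generators that represent a standard sequence for $P$.
\item[(b)] Given $i$ and $g\in\Gamma$, decide whether $g\in PZ_i$. If so, write
$g=b_h^{m_h}\cdots b_{i+1}^{m_{i+1}}z$ with $z\in Z_i$ and polynomially bounded $|m_l|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We descend from $i=h$. Suppose that we have polynomially many words $g_1,\ldots,g_k$ of polynomial length
which generate $P\cap Z_i$. By (\ref{eq:growth}) the integers $a_j=\zeta_i(g_j)$ are polynomially bounded.
If they all vanish, put $b_i=1$ and keep the $g_j$. Otherwise assume $a_1\ne0$ and write $e_i=\sum c_ja_j$.
Reducing $c_2,\ldots,c_k$ modulo $a_1$ and adjusting $c_1$ makes all the $c_j$ polynomially bounded. Put
$$
b_i=g_1^{c_1}\cdots g_k^{c_k},\qquad y_{j,0}=g_jb_i^{-a_j/e_i},\qquad y_{j,l+1}=[y_{j,l},b_i].
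$$
We have $y_{j,h}=1$ and $b_i^{-1}y_{j,l}b_i=y_{j,l}y_{j,l+1}$. Hence the subgroup $Y\le Z_{i-1}$ generated by the $y_{j,l}$
is normalized by $b_i$, and $P\cap Z_i=Y\gp{b_i}$. It follows that $Y=P\cap Z_{i-1}$.
The words $y_{j,l}$ with $l<h$ again have polynomial total length, and there are only $h$ rounds.

(b) Let $l>i$. An element $g\in Z_l$ can lie in $PZ_i$ only if $\zeta_l(g)=m_le_l$ for an integer $m_l$, which we take to be $0$ if $e_l=0$.
In this case replace $g$ by $b_l^{-m_l}g\in Z_{l-1}$. Do this for $l=h,\ldots,i+1$.
By (\ref{eq:growth}), each round increases the size polynomially.
\end{proof}

For $i=0$ part (b) gives the \emph{normal form} of an element of $P$.
The nontrivial $b_i$, together with the relations that equate each $b_i^{\mp1}b_lb_i^{\pm1}$ ($l<i$) to its normal form,
give the usual polycyclic presentation of $P$.

\section{Infinite cyclic extensions}
\label{se:cyclic}

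In this section $K_0\le\Gamma$, the element $t\in\Gamma$ normalizes $K_0$ and has infinite order modulo $K_0$,
and $K=\gp{K_0,t}$. Put $R=\MZ K_0$ and $S=\MZ K$. Both rings are Noetherian, and $S=\bigoplus_jRt^j$ with $Rt^j=t^jR$.
For $a\le b$ define the \emph{window}
$$
S^k_{[a,b]}=\bigoplus_{a\le j\le b}t^jR^k\subseteq S^k .
$$
It is a free $R$-module, with basis the $t^j$-multiples of the standard basis vectors.
We allow $a=-\infty$ and $b=\infty$.

\subsection{Banded systems}

A \emph{banded system} consists of $K_0$, $t$, an integer $d\ge1$, and an $S$-linear map $\varphi:S^m\to S^k$ with
$\varphi(R^m)\subseteq S^k_{[0,d]}$. The entries of $\varphi$ are given in the form $\sum_{j=0}^dr_jt^j$ with $r_j\in R$, and $d$ is written in unary.
Note that $\varphi(S^m_{[a,b]})\subseteq S^k_{[a,b+d]}$.
Every $S$-linear map becomes banded when the images of the basis vectors are multiplied by a suitable power of $t$.
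This amounts to an automorphism of $S^m$ and does not change the image.

For a banded system put $U=\varphi(S^m)$, $V=U\cap S^k_{[0,d]}$, and for $n\ge0$
$$
V_n^+=\varphi(S^m_{[0,n]})\cap S^k_{[0,d]},\qquad V_n^-=\varphi(S^m_{[-n,0]})\cap S^k_{[0,d]}.
$$
These are two ascending chains of submodules of a Noetherian $R$-module.
The \emph{depth} of the system is the least $N\ge1$ such that both chains are constant for $n\ge N$.

\begin{lemma}\label{le:window}
Let $N$ be at least the depth. Then:
\begin{itemize}
\item[(a)] $U\cap S^k_{[0,n+d]}=V+tV+\cdots+t^nV$ for every $n\ge0$;
\item[(b)] $V\subseteq\varphi(S^m_{[-N,N]})$;
\item[(c)] the $S$-module $\ker\varphi$ is generated by $\ker\varphi\cap S^m_{[-N,N]}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) One inclusion is clear. Since $V\supseteq\varphi(R^m)$, an element of the left side can be written as
$\sum_{j=p}^qt^jv_j$ with $v_j\in V$, $p\le0$ and $q\ge n$.
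Suppose $q>n$. Only $t^qv_q$ contributes to degree $q+d$, so $v_q\in S^k_{[0,d-1]}$ and $tv_q\in V$.
We can therefore absorb $t^qv_q=t^{q-1}(tv_q)$ into the preceding term.
Likewise, if $p<0$ then $t^{-1}v_p\in V$, and we can increase $p$.

(b) Let $\varphi(x)\in V$. Write $x=x_-+x_+$, where $x_-$ collects the terms of negative degree in $t$.
Then $\varphi(x_+)\in S^k_{[0,\infty]}$, and also $\varphi(x_+)=\varphi(x)-\varphi(x_-)\in S^k_{[-\infty,d]}$.
So $\varphi(x_+)$ lies in $S^k_{[0,d]}$, and hence so does $\varphi(x_-)$. Therefore $\varphi(x_\pm)\in V_N^\pm$.

(c) Let $x\in\ker\varphi\cap S^m_{[a,b]}$. We use induction on $b-a$.
Multiplying by a power of $t$, we may assume $a=-N$. There is nothing to prove unless $b>N$.
Split $x=x_-+x_+$ as in (b). Then $\varphi(x_+)\in V_N^+$, so $\varphi(x_+)=\varphi(y)$ for some $y\in S^m_{[0,N]}$.
Now $x$ is the sum of the kernel elements $x_-+y\in S^m_{[-N,N]}$ and $x_+-y\in S^m_{[0,b]}$.
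The induction hypothesis applies to the second one.
\end{proof}

If $g$ normalizes $K_0$, the \emph{twist} of an $R$-module by $g$ is obtained by composing the action with conjugation by $g$.
If $Y'\subseteq Y$ are $R$-submodules of an $S$-module, then so are $t^jY'\subseteq t^jY$, and
$t^jY/t^jY'$ is a twist of $Y/Y'$ by a power of $t$.

\begin{lemma}\label{le:monotone}
For either sign and every $n\ge1$, the module $V^\pm_{n+1}/V^\pm_n$ is a subquotient of a twist of
$V^\pm_n/V^\pm_{n-1}$ by a power of $t$.
\end{lemma}

\begin{proof}
An element of $\varphi(S^m_{[0,n+1]})$ has the form $v+ty$ with $v\in V_0^+=\varphi(R^m)$ and $y\in\varphi(S^m_{[0,n]})$.
It lies in $S^k_{[0,d]}$ exactly when $y$ lies in $E=S^k_{[0,d-1]}$. Thus
$$
V_{n+1}^+=V_0^++t(V_n^+\cap E)\qquad(n\ge0).
$$
Hence $V_{n+1}^+/V_n^+$ is a quotient of $t(V_n^+\cap E)/t(V_{n-1}^+\cap E)$, which is a twist of a submodule of $V_n^+/V_{n-1}^+$.
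For the other sign use $V_{n+1}^-=V_0^-+t^{-1}(V_n^-\cap S^k_{[1,d]})$.
\end{proof}

\subsection{Length functions}

A \emph{length function} over a Noetherian ring assigns to each finitely generated module a value in $\MN\cup\{\infty\}$,
takes the value $0$ on the zero module, and is additive on short exact sequences.
In particular, its value does not increase on passing to a subquotient.

Let $\lambda$ be a length function over $R$ which is invariant under twisting by $t$.
Let $M$ be a finitely generated $S$-module. For an $R$-submodule $X\subseteq M$ write
$$
X_n=X+tX+\cdots+t^nX .
$$
Choose a finitely generated $R$-submodule $X$ with $SX=M$, and define
$$
\lambda^\flat(M)=\sup_Y\lambda(Y),\qquad \lambda^\sharp(M)=\lim_{n\to\infty}\frac{\lambda(X_n)}{n},
$$
where $Y$ runs over the finitely generated $R$-submodules of $M$.

\begin{lemma}\label{le:length}
Both $\lambda^\flat$ and $\lambda^\sharp$ are well-defined length functions over $S$.
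If $\lambda^\sharp(M)=0$, then $\lambda^\flat(M)<\infty$.
\end{lemma}

\begin{proof}
If $\lambda(X)=\infty$, the limit is $\infty$. Otherwise, observe that $X_{n+1}/X_n$ is a twist of
$$
X/\bigl(X\cap(t^{-1}X+\cdots+t^{-n-1}X)\bigr).
$$
So the differences $\lambda(X_{n+1})-\lambda(X_n)$ form a nonincreasing sequence of nonnegative integers,
and the limit is their eventual value.
Every finitely generated $R$-submodule $Y$ of $M$ lies in $t^{-c}X_{2c}$ for some $c$, and then
\begin{equation}\label{eq:compare}
\lambda(Y_n)\le\lambda(X_{n+2c})\qquad(n\ge0).
\end{equation}
This shows that the limit does not depend on $X$. If $\lambda^\sharp(M)=0$, then $\lambda(X_n)$ is bounded,
so $\lambda^\flat(M)$ is finite by (\ref{eq:compare}).

It remains to prove additivity. Let $T\subseteq M$ be an $S$-submodule, and denote images in $M/T$ by a bar.
For a finitely generated $R$-submodule $Y\subseteq M$ we have $\lambda(Y)=\lambda(Y\cap T)+\lambda(\overline Y)$.
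We can choose $Y$ so that $Y\cap T$ and $\overline Y$ contain any prescribed finite subsets of $T$ and $M/T$.
Hence $\lambda^\flat$ is additive.

For $\lambda^\sharp$ take an epimorphism $\pi:S^k\to M$ and put $X=\pi(R^k)$.
Represent $U=\pi^{-1}(T)$ as the image of a banded system, and put $Y=\pi(V)$.
Then $SY=T$, and Lemma \ref{le:window}(a) gives
$$
T\cap X_{n+d}=\pi(U\cap S^k_{[0,n+d]})=Y_n .
$$
Therefore $\lambda(X_{n+d})=\lambda(Y_n)+\lambda(\overline X_{n+d})$. Divide by $n$ and pass to the limit.
\end{proof}

\section{Linear systems: polynomial solution}
\label{se:LS}

\subsection{Scales}

\begin{definition}\label{de:scale}
A \emph{$(q,C)$-scale} on a subgroup $K\le\Gamma$ is a list $\lambda_0,\ldots,\lambda_q$ of length functions over $\MZ K$
with the following properties.
\begin{itemize}
\item[(S1)] Each $\lambda_a$ is invariant under twisting by the normalizer of $K$ in $\Gamma$.
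\item[(S2)] If $\lambda_a(M)=0$ for all $a$, then $M=0$.
\item[(S3)] Suppose that some list of generators of $K$ and some presentation of a $\MZ K$-module $M$ have total size at most $s$.
If $T\subseteq M$ is a submodule and $\lambda_b(T)=0$ for all $b>a$, then $\lambda_a(T)\le s^C$.
\end{itemize}
\end{definition}

In (S3) nothing is assumed about the size of the generators of $T$, and for $a=q$ the condition on $T$ is empty.
We prove the following two statements together, by induction on $i=0,\ldots,h$.
\begin{itemize}
\item[$(A_i)$] There is a polynomial time algorithm for $\LS$ over $\MZ K$, where the subgroup $K\le Z_i$ is part of the input.
\item[$(B_i)$] There are constants $q$ and $C$ such that every $K\le Z_i$ has a $(q,C)$-scale.
\end{itemize}
For $i=0$ the ring is $\MZ$, and $(A_0)$ is the theorem of Kannan and Bachem.
For $(B_0)$ let $\lambda_0$ be the composition length and let $\lambda_1$ be the rank.
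A subgroup of rank $0$ lies in the torsion subgroup of $M$, whose order divides a nonzero minor of the presentation matrix
(or is $1$). So (S3) follows from Hadamard's inequality.

\begin{proposition}\label{pr:depth}
Assume $(A_i)$ and $(B_i)$. Then the depth of a banded system with $K_0\le Z_i$ is bounded by a polynomial in its size.
\end{proposition}

\begin{proof}
Let $s$ be the size of the system, and let $\lambda_0,\ldots,\lambda_q$ be a $(q,C)$-scale on $K_0$.
We treat the chain $V_n=V_n^+$. The other one is symmetric.

By (\ref{eq:growth}), the matrix over $R$ of the map $\varphi:S^m_{[0,n]}\to S^k_{[0,n+d]}$ can be written down in time polynomial in $s+n$.
The module $V_n$ is the image under $\varphi$ of the kernel of the composite of this map with the projection onto $S^k_{[d+1,n+d]}$.
A single application of $(A_i)$ therefore gives generators of $V_n$, that is, a presentation of $S^k_{[0,d]}/V_n$, of size polynomial in $s+n$.
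By (S3) there is an integer constant $C'$ such that every submodule $T$ of $S^k_{[0,d]}/V_n$ satisfies
\begin{equation}\label{eq:bound}
\lambda_b(T)=0\ \text{ for all } b>a\quad\Longrightarrow\quad\lambda_a(T)\le(s+n)^{C'}.
\end{equation}

Put $D_n=V_n/V_{n-1}$ for $n\ge1$. By Lemma \ref{le:monotone} and (S1), each sequence $\lambda_a(D_n)$ is nonincreasing in $n$.
Define
$$
n_{q+1}=0,\qquad n_a=n_{a+1}+(s+n_{a+1})^{C'}\quad(a=q,\ldots,0).
$$
We claim that $\lambda_b(D_n)=0$ whenever $b\ge a$ and $n>n_a$.
This is vacuous for $a=q+1$. Assume it for $a+1$, let $n>n_a$, and put $T=V_n/V_{n_{a+1}}$.
By additivity $\lambda_b(T)=0$ for all $b>a$. Hence (\ref{eq:bound}) gives
$$
(n-n_{a+1})\,\lambda_a(D_n)\le\sum_{j=n_{a+1}+1}^n\lambda_a(D_j)=\lambda_a(T)\le(s+n_{a+1})^{C'}<n-n_{a+1}.
$$
So $\lambda_a(D_n)=0$, and the claim follows.

By (S2) we have $D_n=0$ for all $n>n_0$. Since $q$ and $C'$ are constants, $n_0$ is a polynomial in $s$.
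\end{proof}

\begin{proposition}\label{pr:step}
Assume $(A_i)$ and $(B_i)$. Given a banded system with $K_0\le Z_i$, one can do the following in polynomial time:
\begin{itemize}
\item[(a)] compute generators of $\ker\varphi$;
\item[(b)] solve $\varphi(x)=w$, or find that there is no solution, for a given $w\in S^k_{[0,d]}$;
\item[(c)] compute generators of the $R$-modules $V$ and $U\cap R^k$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $N$ be the bound from Proposition \ref{pr:depth}. The restriction
$$
\psi:S^m_{[-N,N]}\to S^k_{[-N,N+d]}
$$
of $\varphi$ is given by a matrix over $R$ that can be computed in polynomial time.
By Lemma \ref{le:window}(b,c) we may replace $\varphi$ by $\psi$ in (a) and (b).
The two modules in (c) are the intersections of the image of $\psi$ with $S^k_{[0,d]}$ and with $S^k_{[0,0]}$.
Each is the image under $\psi$ of the kernel of $\psi$ followed by a coordinate projection. Now apply $(A_i)$.
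\end{proof}

\begin{proposition}\label{pr:induction}
The statements $(A_i)$ and $(B_i)$ hold for all $i\le h$.
\end{proposition}

\begin{proof}
Assume $(A_i)$ and $(B_i)$, and let $K\le Z_{i+1}$. Compute a standard sequence for $K$.
If $e_{i+1}=0$, then $K\le Z_i$ and there is nothing to do, because a scale can be lengthened by appending zero functions.
Otherwise we are in the setting of Section \ref{se:cyclic}, with
$$
K_0=K\cap Z_i=\gp{b_1,\ldots,b_i},\qquad t=b_{i+1}.
$$
An element $g\in K$ lies in $K_0t^j$ for $j=\zeta_{i+1}(g)/e_{i+1}$.
Hence a matrix over $S=\MZ K$ can be converted into a banded system in polynomial time.
After multiplying a given vector $w$ by a power of $t$ and increasing $d$, we may also assume $w\in S^k_{[0,d]}$.
So $(A_{i+1})$ follows from Proposition \ref{pr:step}.

Let $\lambda_0,\ldots,\lambda_q$ be the scale on $K_0$. We show that the list
$$
\lambda_0^\flat,\ \lambda_0^\sharp,\ \lambda_1^\flat,\ \lambda_1^\sharp,\ \ldots,\ \lambda_q^\flat,\ \lambda_q^\sharp,
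$$
in this order, is a scale on $K$ with a constant independent of $K$. Its members are length functions by Lemma \ref{le:length}.

If $g$ normalizes $K$, then $g$ normalizes $K_0$, and $gtg^{-1}\in tK_0$ because $[\Gamma,Z_{i+1}]\le Z_i$.
So twisting an $S$-module by $g$ changes neither its $R$-submodules nor the operation $X\mapsto X_n$.
Thus (S1) for $K$ follows from (S1) for $K_0$.
If all $\lambda_a^\flat$ vanish on $M$, then every finitely generated $R$-submodule of $M$ is zero. This gives (S2).

For (S3), let $K$ and $M$ be given by data of size $s$. Write $M=S^k/U$, where $U$ is the image of a banded system of size
polynomial in $s$. Let $\pi:S^k\to M$ be the quotient map, and put
$$
X=\pi(S^k_{[0,d]})\cong S^k_{[0,d]}/V,\qquad X'=S^k_{[0,d]}/(V+S^k_{[0,d-1]}).
$$
By Proposition \ref{pr:step}(c), both $R$-modules have presentations of size polynomial in $s$.
So by (S3) for $K_0$ there is a number $p$, polynomial in $s$, such that every $R$-submodule $Y$ of $X$ or of $X'$ satisfies
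\begin{equation}\label{eq:p}
\lambda_b(Y)=0\ \text{ for all } b>a\quad\Longrightarrow\quad\lambda_a(Y)\le p.
\end{equation}
We need two facts about $M$. First, $X_n=\pi(S^k_{[0,n+d]})$, so by Lemma \ref{le:window}(a) we have for $n\ge1$
\begin{equation}\label{eq:layers}
X_n/X_{n-1}\cong S^k_{[0,n+d]}/(t^nV+S^k_{[0,n+d-1]}),
\end{equation}
which is a twist of $X'$ by a power of $t$. Second,
\begin{equation}\label{eq:halves}
\pi(S^k_{[0,\infty]})\cap\pi(S^k_{[-\infty,d]})=X .
\end{equation}
Indeed, let $f_+\in S^k_{[0,\infty]}$ and $f_-\in S^k_{[-\infty,d]}$ have the same image.
Then $f_+-f_-=u_++u_-$ with $u_+\in\sum_{j\ge0}t^jV$ and $u_-\in\sum_{j<0}t^jV$.
The element $f_+-u_+=f_-+u_-$ has the same image again, and it lies in $S^k_{[0,d]}$.

Now let $T\subseteq M$ be an $S$-submodule with $\lambda_b^\flat(T)=0$ for all $b>a$.
To prove (S3) it suffices to show that $\lambda_a^\sharp(T)\le p$, and that $\lambda_a^\flat(T)\le p$ if $\lambda_a^\sharp(T)=0$.

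By (\ref{eq:layers}), the module $T\cap X_n$ has a filtration with $n+1$ factors, each of which embeds in $X$ or in a twist of $X'$.
All $\lambda_b$ with $b>a$ vanish on these factors. So (\ref{eq:p}) gives $\lambda_a(T\cap X_n)\le(n+1)p$.
Take a finitely generated $R$-submodule $Y$ with $SY=T$. For some $c$ we have $t^cY\subseteq X_{2c}$, and then
$t^cY_n\subseteq T\cap X_{n+2c}$ for all $n$. Hence $\lambda_a^\sharp(T)\le p$.

Finally, suppose $\lambda_a^\sharp(T)=0$. By Lemma \ref{le:length} the number $\ell=\lambda_a^\flat(T)$ is finite.
Choose a finitely generated $R$-submodule $Y\subseteq T$ with $\lambda_a(Y)=\ell$. For every $c$,
$$
\lambda_a(t^cY\cap t^{-c}Y)=2\ell-\lambda_a(t^cY+t^{-c}Y)\ge\ell .
$$
For large $c$ we have $t^cY\subseteq\pi(S^k_{[0,\infty]})$ and $t^{-c}Y\subseteq\pi(S^k_{[-\infty,d]})$.
By (\ref{eq:halves}) the intersection then lies in $T\cap X$, and (\ref{eq:p}) gives $\ell\le p$.
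\end{proof}

\begin{theorem}\label{th:LS}
For every finitely generated virtually nilpotent group $Q$, the problem $\LS$ over $\MZ Q$ is solvable in deterministic polynomial time.
\end{theorem}

\begin{proof}
Choose a subgroup $K$ of finite index in $Q$ that embeds in some $\Gamma=\UT_\nu(\MZ)$.
The ring $\MZ Q$ is a free $\MZ K$-module of finite rank, so a system over $\MZ Q$ is also a system over $\MZ K$.
Words are converted to matrices using (\ref{eq:growth}), and back using Lemma \ref{le:standard}. Apply $(A_h)$.
\end{proof}

\subsection{Elimination}

\begin{theorem}\label{th:elimination}
Given $P\le\Gamma$ and a $\MZ\Gamma$-submodule $L\subseteq(\MZ\Gamma)^k$, one can compute generators of the
$\MZ P$-module $L\cap(\MZ P)^k$ in polynomial time.
\end{theorem}

\begin{proof}
Put $P_i=PZ_i$, so that $P_0=P$, $P_h=\Gamma$ and $P_i=\gp{P_{i-1},z_i}$.
Since $[\Gamma,z_i]\le Z_{i-1}$, the subgroup $P_{i-1}$ is normal in $P_i$, and
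$$
P_i/P_{i-1}\cong Z_i/(P\cap Z_i)Z_{i-1}\cong\MZ/e_i\MZ .
$$
Here $e_i$ comes from a standard sequence for $P$, so it is polynomially bounded.
Given $g\in P_i$, Lemma \ref{le:standard}(b) finds $z\in Z_i$ with $g\in Pz$.
Then $g\in P_{i-1}z_i^j$ for the polynomially bounded exponent $j=\zeta_i(z)$.

We compute generators of the $\MZ P_i$-modules $L_i=L\cap(\MZ P_i)^k$ for $i=h,\ldots,0$.
Suppose that $L_i$ is known. If $e_i=0$, represent $L_i$ as the image of a banded system with $K_0=P_{i-1}$ and $t=z_i$.
Then $L_{i-1}=U\cap R^k$, and Proposition \ref{pr:step}(c) applies by $(A_h)$ and $(B_h)$.
If $e_i>0$, then $\MZ P_i$ is a free $\MZ P_{i-1}$-module with basis $z_i^j$, $0\le j<e_i$.
Over $\MZ P_{i-1}$ the module $L_i$ is generated by the $z_i^j$-multiples of its known generators.
Its intersection with the direct summand $(\MZ P_{i-1})^k$ is found by one kernel computation, using $(A_h)$.
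Each of the $h$ rounds takes time polynomial in the size of its input.
\end{proof}

\section{The membership problem: polynomial solution}
\label{se:MP}

Fix $r$, and let $W=\MZ^r\wr\Gamma$, with base $B=(\MZ\Gamma)^r$. Write $\bar x$ for the image of $x\in W$ in $\Gamma$.
By (\ref{eq:growth}), a word in given elements of $W$ can be evaluated in polynomial time.
Every $\MZ\Gamma$-submodule $U\subseteq B$ is normal in $W$. Algorithm \ref{al:MP} decides membership in $W/U$, with $U$ part of the input.

\begin{algorithm}[ht]
\caption{Membership in $W/U$}
\label{al:MP}
\begin{algorithmic}[1]
\REQUIRE Elements $w,h_1,\ldots,h_k\in W$ and generators of a submodule $U\subseteq B$.
\ENSURE $Yes$ if $w\in HU$, where $H=\gp{h_1,\ldots,h_k}$, and $No$ otherwise.
\STATE Compute a standard sequence $b_1,\ldots,b_h$ for $P=\gp{\bar h_1,\ldots,\bar h_k}$, as words in the $\bar h_j$.
Let $\tilde b_i\in H$ be the values of the same words in the $h_j$.
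\STATE If $\bar w\notin P$, return $No$.
\STATE For $x\in W$ such that $\bar x\in P$ has normal form $b_h^{m_h}\cdots b_1^{m_1}$, let
$\rho(x)=x(\tilde b_h^{m_h}\cdots\tilde b_1^{m_1})^{-1}\in B$.
\STATE Compute $v_0=\rho(w)$ and the list $v_1,\ldots,v_p$ of all $\rho(h_j)$ and all
$\rho(\tilde b_i^{\mp1}\tilde b_l\tilde b_i^{\pm1})$ with $l<i$.
\STATE Compute generators of $L=\{(x_0,\ldots,x_p)\in(\MZ\Gamma)^{p+1}\mid\sum x_jv_j\in U\}$.
\STATE Compute generators of $L\cap(\MZ P)^{p+1}$.
\STATE Return $Yes$ if their $x_0$-coordinates generate $\MZ P$ as a left ideal, and $No$ otherwise.
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{pr:algorithm}
Algorithm \ref{al:MP} is correct and runs in polynomial time.
\end{proposition}

\begin{proof}
Let $B_0=\MZ Pv_1+\cdots+\MZ Pv_p$. This is a normal subgroup of $H$ contained in $H\cap B$.
The group $H/B_0$ is generated by the $\tilde b_i$, and they satisfy the defining relations of $P$ there.
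So the natural map $H/B_0\to P$ is an isomorphism, and $H\cap B=B_0$.

If $\bar w\notin P$, then $w\notin HU$. Otherwise $w\in HU$ if and only if $v_0\in HU\cap B=B_0+U$.
This holds exactly when $L\cap(\MZ P)^{p+1}$ contains a vector with $x_0=1$, which is what line 7 tests.

Lines 1--4 take polynomial time by Lemma \ref{le:standard}.
The module $L$ is a coordinate projection of the module of relations among the $v_j$ and the generators of $U$.
So lines 5 and 7 take polynomial time by $(A_h)$, and line 6 does by Theorem \ref{th:elimination}.
\end{proof}

\begin{theorem}\label{th:uniform}
Fix $r,c\ge1$. Let $F$ be free on $x_1,\ldots,x_r$, let $N=\gamma_{c+1}(F)$ be the $(c+1)$-st term of its lower central series,
and let $E=F/[N,N]$. There is a deterministic polynomial time algorithm which, given a finite set $\mathcal R\subset F$ and
$w,h_1,\ldots,h_k\in F$, decides whether $w\in\gp{h_1,\ldots,h_k}$ in the group $E/\ncl(\mathcal R)$.
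\end{theorem}

\begin{proof}
The free nilpotent group $Q=F/N$ is torsion-free, so we may assume $Q\le\Gamma$.
By the Magnus embedding, $E\le\MZ^r\wr Q\le W$.

Let $Y_j\subset E$ consist of the commutators $[u,y_1,\ldots,y_j]$ with $u\in\mathcal R$ and
$y_i\in\{x_1^{\pm1},\ldots,x_r^{\pm1}\}$; thus $Y_0=\mathcal R$.
The set $Y_c$ lies in $N/[N,N]\subseteq(\MZ Q)^r$, so its normal closure in $E$ is $U_0=\MZ Q\,Y_c$.
The subgroup $\gp{Y_0,\ldots,Y_{c-1}}U_0$ is normal in $E$, because $y^{-1}vy=v[v,y]$. Hence it equals $\ncl(\mathcal R)$.
So we have to decide whether $w\in HU_0$, where $H=\gp{h_1,\ldots,h_k,Y_0,\ldots,Y_{c-1}}$.

Put $U=\MZ\Gamma\,Y_c\subseteq B$. The decomposition $\MZ\Gamma=\bigoplus_{g\in\Gamma/Q}g\,\MZ Q$ shows that $U\cap(\MZ Q)^r=U_0$.
Since $w$ and $H$ lie in $\MZ^r\wr Q$, we have $w\in HU_0$ if and only if $w\in HU$. Apply Algorithm \ref{al:MP}.
\end{proof}

\begin{theorem}\label{th:MP}
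Let $G$ be a finitely generated group with an abelian normal subgroup $A$ such that $G/A$ is virtually nilpotent.
Then $\MP$ in $G$ is decidable in deterministic polynomial time.
\end{theorem}

\begin{proof}
Choose a normal subgroup $G_1\ge A$ of finite index in $G$ with $G_1/A$ nilpotent.
For suitable $r$ and $c$ the group $G_1$ is a quotient of $E$.
By Hall's theorem $G_1=E/\ncl(\mathcal R)$ for a finite set $\mathcal R$. So Theorem \ref{th:uniform} solves $\MP$ in $G_1$.

Given $H=\gp{h_1,\ldots,h_k}\le G$, compute its image in the fixed finite group $G/G_1$, together with a transversal of $H\cap G_1$ in $H$.
The transversal can be taken to consist of products of at most $|G/G_1|$ of the $h_j^{\pm1}$.
The corresponding Schreier generators of $H\cap G_1$ have polynomial total length.
If $w\notin HG_1$, the answer is $No$. Otherwise $w\tau^{-1}\in G_1$ for some $\tau$ in the transversal,
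and it remains to test whether $w\tau^{-1}\in H\cap G_1$. All these words are rewritten in the generators of $G_1$ in linear time.
\end{proof}

\section{The membership problem: lower bound}
\label{se:hard}

We encode Boolean variables by elements of $Q$ whose character values can be switched on and off separately.
For powers of a single element this idea goes back to Plaisted \cite{Plaisted}.
We need to find such elements of short length, and to make them commute using few relations.

\subsection{Independent families}

Call elements $g_1,\ldots,g_m$ of a group \emph{independent} if, in the abelianization of $\gp{g_1,\ldots,g_m}$,
no $g_i$ lies in the subgroup generated by the others.
It suffices to check the latter condition in some abelian quotient of a subgroup containing all the $g_i$.
Subfamilies of independent families are independent.
Since characters separate the points of an abelian group, an independent family has characters
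\begin{equation}\label{eq:characters}
\chi_i:\gp{g_1,\ldots,g_m}\to\MC^*,\qquad \chi_i(g_i)\ne1,\qquad \chi_i(g_l)=1\quad(l\ne i).
\end{equation}

\begin{lemma}\label{le:independent}
Let $Q$ be a finitely generated solvable group which is not virtually nilpotent.
Given $m$, one can compute in time polynomial in $m$ an independent family of $m$ words lying in $[Q,Q]$.
\end{lemma}

\begin{proof}
Let $j\ge1$ be maximal such that $Q/Q^{(j)}$ is virtually nilpotent, where $Q^{(j)}$ is the $j$-th derived subgroup.
Put $A=Q^{(j)}/Q^{(j+1)}$. This is a finitely generated module over the polycyclic group $Q/Q^{(j)}$.

Following Milnor and Wolf, we first find $a\in A$ and $t\in Q$ such that $\MZ[t^{\pm1}]a$ is not finitely generated as a group,
or $t$ has an eigenvalue on $\MZ[t^{\pm1}]a\otimes\MC$ which is not a root of unity.
Suppose there are none. A polycyclic group is a product of finitely many cyclic subgroups, so $A$ is then a finitely generated group.
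All eigenvalues of $Q$ on $A\otimes\MC$ are roots of unity.
An integer matrix with such eigenvalues which is congruent to $1$ modulo $3$ is unipotent: for an eigenvalue $\omega$, the
algebraic integer $(\omega-1)/3$ has all conjugates of modulus less than $1$, so it is zero.
By Kolchin's theorem, some subgroup of finite index in $Q$ therefore acts nilpotently on $A$.
Then $Q/Q^{(j+1)}$ is virtually nilpotent, contrary to the choice of $j$.

Write $\MZ[t^{\pm1}]a\cong\MZ[x^{\pm1}]/I$. If every prime ideal containing $I$ were maximal or generated by a cyclotomic polynomial,
this module would have a finite filtration whose factors are finite fields or cyclotomic rings. That contradicts the choice of $a$ and $t$.
So $I$ is contained in $(p)$ for a prime $p$, or in $(f)$ for an irreducible polynomial $f\in\MZ[x]$ of positive degree
whose roots are neither zero nor roots of unity.
Lift $a$ to $Q^{(j)}$. For a Laurent polynomial $u=\sum c_lx^l$ put
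$$
g(u)=\prod_lt^la^{c_l}t^{-l}.
$$
The subgroup generated by the $t^lat^{-l}$ maps onto the additive group of $\MZ[x^{\pm1}]/I$, and $g(u)$ maps to $u$.
If $I\subseteq(p)$, the words $g(x),\ldots,g(x^m)$ are independent, as one sees in $\MF_p[x^{\pm1}]$.

Suppose $I\subseteq(f)$. By the pigeonhole principle, fix $e\ge1$ such that $|\alpha^e-1|\le1/2$ for every root $\alpha$ of $f$ with $|\alpha|=1$.
Let $p_1,\ldots,p_m$ be the first $m$ primes, and put
$$
\Pi=p_1\cdots p_m,\qquad k=\lceil\log_2\Pi\rceil,\qquad u_i=(\Pi/p_i)(x^e-1)^k .
$$
The element $(x^e-1)^k$ has infinite additive order modulo $f$. So the $g(u_i)$ are independent, but they are too long.
We replace $u_i$ by a Laurent polynomial with bounded coefficients that is congruent to it modulo $f$.

For a root $\alpha$ of $f$ let $\epsilon_\alpha\in\{-1,0,1\}$ be the sign of $\log|\alpha|$, and let $\Lambda_\alpha$ be
the polynomial of degree less than $\deg f$ that equals $1$ at $\alpha$ and $0$ at the other roots.
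We have $|u_i(\alpha)|\le(2|\alpha^e-1|)^k$. So if $\kappa$ is a sufficiently large constant multiple of $k$, then $\kappa\ge ek$ and
$|u_i(\alpha)|\le|\alpha|^{\epsilon_\alpha\kappa}$ for all roots $\alpha$. The Laurent polynomial
$$
u_i^*=\sum_\alpha u_i(\alpha)\,(x/\alpha)^{\epsilon_\alpha\kappa}\Lambda_\alpha
$$
has real coefficients, the sum of whose absolute values is bounded by a constant. It agrees with $u_i$ at the roots of $f$.
Hence $u_i^*=u_i-fv$ for a real Laurent polynomial $v$ with exponents in $[-\kappa,\kappa]$.
Among all $v$ with exponents in this range, find the one minimizing the Euclidean norm of $u_i-fv$.
This is a rational least squares problem, solvable in polynomial time.
Round the coefficients of this $v$ to integers, obtaining $v'$.
Then $u_i'=u_i-fv'$ has bounded integer coefficients and exponents $O(\kappa)$.
The words $g(u_1'),\ldots,g(u_m')$ are independent and have length $O(\kappa^2)$.
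\end{proof}

The next lemma shows that a subgroup generated by short words has a small generating set of short words,
unless it contains a large independent family of short words.

\begin{lemma}\label{le:generation}
Let $H$ be a solvable subgroup of derived length at most $d$ in a finitely generated group.
Suppose that $H$ is generated by a finite set $\Sigma$ of words of length at most $L$.
Then $H$ is generated by a union of at most $d$ independent families of words of length at most $4^{d^2}L$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.
Let $T_1$ be a minimal subset of $\Sigma$ that generates $H$ modulo $H^{(1)}$. It is independent. Put
$$
T_{k+1}=T_k\cup\{[\tau,\sigma]\mid\tau\in T_k,\ \sigma\in\Sigma\}.
$$
We claim that $T_k$ generates $H$ modulo $H^{(k)}$. Assume this for some $k\ge1$, and pass to the quotient by $H^{(k+1)}$.
Then $A=H^{(k)}$ is abelian, and $H=H_1A$ with $H_1=\gp{T_{k+1}}$. We have to show that $H=H_1$.
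The subgroup $H_1\cap A$ is normal in $H$, so we may factor it out and assume $H_1\cap A=1$.
Now $H_1\cong H/A$ is generated by $T_k$.

Let $\sigma\in\Sigma$. For $\tau\in T_k$ we have $\sigma^{-1}\tau\sigma=\tau[\tau,\sigma]\in H_1$, so $\sigma^{-1}H_1\sigma\le H_1$.
Write $\sigma=ya$ with $y\in H_1$ and $a\in A$. Then $a^{-1}H_1a\le H_1$, whence $[H_1,a]\le H_1\cap A=1$. So $a$ is central.
Thus $H$ is generated by $H_1$ and central elements, which gives $A\le H^{(1)}\le H_1$. This proves the claim.

So $T_d$ generates $H$, and its words have length at most $4^{d-1}L$.
The set $T_d\setminus T_1$ generates a subgroup of $H^{(1)}$, to which the induction hypothesis applies.
It remains to note that $(d-1)^2+(d-1)\le d^2$.
\end{proof}

\subsection{Encoding Boolean formulas}

Take Boolean variables $\xi_1,\ldots,\xi_m$. Label the members of an independent family of $3m$ elements of $Q$
as $q_1,\ldots,q_m$ and $g_\ell$, where $\ell$ runs over the $2m$ literals $\xi_j,\neg\xi_j$.
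Let $H$ be generated by the $g_\ell$. Let $\Sigma$ consist of all words $y^{-1}y'$, where $y$ is a product of
at most $m$ distinct $g_\ell$ and $y'$ is the product of the same elements in any order.
An \emph{$m$-frame} in $Q$ is such a family of words together with a finite set $Y$ of words satisfying
$$
\Sigma\subseteq\gp{Y}\le[H,H].
$$

\begin{lemma}\label{le:frame}
Let $Q$ be a finitely generated solvable group which is not virtually nilpotent.
Then $Q$ has $m$-frames of total length polynomial in $m$.
If $[Q,Q]$ is nilpotent, they can be computed in time polynomial in $m$.
\end{lemma}

\begin{proof}
Suppose that $[Q,Q]$ is nilpotent of class $c$. Take the family from Lemma \ref{le:independent}.
Let $Y$ consist of the left-normed commutators of weights $2,\ldots,c$ in the $g_\ell$. These generate $[H,H]$.

In general, let $d$ be the derived length of $Q$. By Lemma \ref{le:independent} there is an independent family of $3m$ words of length at most
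$L_0$, where $L_0$ is polynomial in $m$. Put $L_{j+1}=4^{d^2}\cdot2mL_j$.
Let $j<d$ be maximal such that $Q^{(j)}$ contains an independent family of $3m$ words of length at most $L_j$, and take such a family.
The corresponding set $\Sigma$ lies in $[H,H]\le Q^{(j+1)}$ and consists of words of length at most $2mL_j$.
By Lemma \ref{le:generation}, the group $\gp{\Sigma}$ is generated by a union $Y$ of at most $d$ independent families of words of length at most $L_{j+1}$.
By the maximality of $j$, each of them has fewer than $3m$ members.
\end{proof}

\begin{proposition}\label{pr:reduction}
Given an $m$-frame in $Q$ and a $3$-CNF formula $\Phi$ in $\xi_1,\ldots,\xi_m$, one can compute in polynomial time an instance of
$\MP$ in $\MZ\wr Q$ which is positive if and only if $\Phi$ is unsatisfiable.
\end{proposition}

\begin{proof}
We may assume that no clause mentions a variable twice. In the base $\MZ Q$ put
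$$
q_0=1,\qquad u_\ell=g_\ell-1,\qquad s_j=u_{\xi_j}+u_{\neg\xi_j}.
$$
Let $L$ be the $\MZ H$-submodule of $\MZ Q$ generated by the following elements:
\begin{itemize}
\item[(i)] $y-1$, for $y\in Y$;
\item[(ii)] $\prod_{\ell\in\mathcal C}u_{\neg\ell}$, for each clause $\mathcal C$ of $\Phi$, with the factors in a fixed order;
\item[(iii)] $q_j-s_jq_{j-1}$, for $1\le j\le m$.
\end{itemize}
Each is a signed sum of at most eight words of polynomial length, so it is represented by a word of polynomial length in $\MZ\wr Q$.
Together with the elements $g_\ell$ of the top group they generate the subgroup $L\rtimes H$.
Our instance asks whether the base element $q_m$ lies in this subgroup, that is, in $L$.

Suppose that $\Phi$ is unsatisfiable. By (iii) we have $q_m\equiv s_m\cdots s_1$ modulo $L$.
This product is a sum over the truth assignments, and the term of an assignment is the product of the $u_\ell$ over its true literals.
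By (i) the module $L$ contains $z-1$ for all $z\in\gp{Y}$. Hence it contains $y'-y=y(y^{-1}y'-1)$ for all $y,y'$ as in the definition of $\Sigma$.
So the factors of a term can be reordered modulo $L$.
Every assignment falsifies a clause $\mathcal C$, and then its term has the factors $u_{\neg\ell}$, $\ell\in\mathcal C$.
Moving them to the right end, we see from (ii) that the term lies in $L$. Thus $q_m\in L$.

Suppose that $\Phi$ has a satisfying assignment. Let $\chi$ be the restriction to $H$ of the product of the characters
(\ref{eq:characters}) that belong to the true literals, and extend it linearly to $\MZ H$.
Then $\chi(u_\ell)\ne0$ exactly when $\ell$ is true. In particular, $\chi(s_j)\ne0$ for all $j$.
By independence the cosets $Hq_0,\ldots,Hq_m$ are distinct. So $\bigoplus_j\MZ Hq_j$ is a free $\MZ H$-module, and it contains $L$.
Define a homomorphism $\psi$ from this module to $\MC$, on which $H$ acts through $\chi$, by
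$$
\psi(q_0)=1,\qquad \psi(q_j)=\chi(s_j)\cdots\chi(s_1).
$$
It kills (i) because $Y\subseteq[H,H]$, it kills (ii) because each clause has a true literal, and it kills (iii) by definition.
Since $\psi(q_m)\ne0$, we have $q_m\notin L$.
\end{proof}

\begin{theorem}\label{th:hard}
Let $Q$ be a finitely generated solvable group which is not virtually nilpotent.
Then $\MP$ in $\MZ\wr Q$ is $\coNP$-hard under polynomial time many-one reductions with polynomial advice.
No advice is needed if $Q$ is virtually nilpotent-by-abelian.
\end{theorem}

\begin{proof}
Apply Proposition \ref{pr:reduction}, with frames from Lemma \ref{le:frame} as advice.
For the second statement, take a subgroup $Q_1$ of finite index with $[Q_1,Q_1]$ nilpotent.
It is finitely generated and not virtually nilpotent. So frames in $Q_1$, which are also frames in $Q$, can be computed in polynomial time.
\end{proof}

\begin{theorem}\label{th:dichotomy}
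Assume $\NP\not\subseteq\Ppoly$. For a finitely generated solvable group $Q$ the following are equivalent:
\begin{itemize}
\item[(a)] $Q$ is virtually nilpotent;
\item[(b)] $\MP$ is in $\cP$ for every finitely generated group that has an abelian normal subgroup with quotient $Q$;
\item[(c)] $\MP$ in $\MZ\wr Q$ is in $\BPP$.
\end{itemize}
\end{theorem}

\begin{proof}
Theorem \ref{th:MP} gives (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear.
If (c) holds and (a) fails, then Theorem \ref{th:hard} and the inclusion $\BPP\subseteq\Ppoly$ give $\coNP\subseteq\Ppoly$.
Since $\Ppoly$ is closed under complementation, this contradicts the assumption.
\end{proof}

We close with three comments on the limits of these results.
The degree of the polynomial in Theorem \ref{th:MP} depends on the group, and our proof makes it very large.
The unary convention of Section \ref{se:model} is essential: the elements $t^{\Pi/p_i}$ of an infinite cyclic group are independent,
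so by Proposition \ref{pr:reduction} membership in $\MZ\wr\MZ$ is $\coNP$-hard once exponents are written in binary.
Finally, for virtually nilpotent-by-abelian $Q$ the equivalence of (a) and (b) needs only $\cP\ne\NP$.
We do not know whether this weaker assumption suffices for all solvable $Q$.

\begin{thebibliography}{99}

\bibitem{Asch}
M.~Aschenbrenner, \emph{Ideal membership in polynomial rings over the integers},
J. Amer. Math. Soc. 17 (2004), pp.~407--441.

\bibitem{BCM}
G.~Baumslag, F.~B. Cannonito, and C.~F. Miller III, \emph{Computable algebra and group embeddings},
J. Algebra 69 (1981), pp.~186--212.

\bibitem{Hall}
P.~Hall, \emph{Finiteness conditions for soluble groups},
Proc. London Math. Soc. (3) 4 (1954), pp.~419--436.

\bibitem{KB}
R.~Kannan and A.~Bachem, \emph{Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix},
SIAM J. Comput. 8 (1979), pp.~499--507.

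\bibitem{KL}
R.~M. Karp and R.~J. Lipton, \emph{Some connections between nonuniform and uniform complexity classes},
Proc. 12th ACM Symposium on Theory of Computing, 1980, pp.~302--309.

\bibitem{Lohrey}
M.~Lohrey, \emph{Membership problems in infinite groups}, Proc. Computability in Europe, 2024.

\bibitem{MMNV}
J.~Macdonald, A.~Myasnikov, A.~Nikolaev, and S.~Vassileva,
\emph{Logspace and compressed-word computations in nilpotent groups}, arXiv:1503.03888.

\bibitem{MR}
K.~Madlener and B.~Reinert, \emph{A generalization of Gr\"obner bases algorithms to nilpotent group rings},
Appl. Algebra Engrg. Comm. Comput. 8 (1997), pp.~103--123.

\bibitem{Magnus}
W.~Magnus, \emph{On a theorem of Marshall Hall}, Ann. of Math. 40 (1939), pp.~764--768.

\bibitem{MU}
A.~Miasnikov and A.~Ushakov, \emph{Quantum polynomial-time conjugacy in metabelian groups}, arXiv:2610.27250.

\bibitem{Milnor}
J.~Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. 2 (1968), pp.~447--449.

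\bibitem{MRUV}
A.~Myasnikov, V.~Roman'kov, A.~Ushakov, and A.~Vershik, \emph{The word and geodesic problems in free solvable groups},
Trans. Amer. Math. Soc. 362 (2010), pp.~4655--4682.

\bibitem{NU}
A.~Nikolaev and A.~Ushakov, \emph{Subset sum problem in polycyclic groups}, arXiv:1703.07406.

\bibitem{NR}
D.~G. Northcott and M.~Reufel, \emph{A generalization of the concept of length},
Quart. J. Math. 16 (1965), pp.~297--321.

\bibitem{Plaisted}
D.~A. Plaisted, \emph{Sparse complex polynomials and polynomial reducibility},
J. Comput. System Sci. 14 (1977), pp.~210--221.

\bibitem{Rom74}
N.~S. Romanovskii, \emph{Certain algorithmic problems for solvable groups},
Algebra i Logika 13 (1974), pp.~26--34.

\bibitem{Rom80}
N.~S. Romanovskii, \emph{The occurrence problem for extensions of abelian groups by nilpotent groups},
Sibirsk. Mat. Zh. 21 (1980), pp.~170--174.

\bibitem{SVV}
L.~Salce, P.~V\'amos, and S.~Virili, \emph{Length functions, multiplicities and algebraic entropy},
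Forum Math. 25 (2013), pp.~255--282.

\bibitem{Segal}
D.~Segal, \emph{Polycyclic Groups}, Cambridge University Press, 1983.

\bibitem{Umirbaev}
U.~U. Umirbaev, \emph{Occurrence problem for free solvable groups},
Algebra and Logic 34 (1995), pp.~112--124.

\bibitem{Ushakov}
A.~Ushakov, \emph{Algorithmic theory of free solvable groups: randomized computations}, arXiv:1407.1691.

\bibitem{Wolf}
J.~A. Wolf, \emph{Growth of finitely generated solvable groups and curvature of Riemannian manifolds},
J. Differential Geom. 2 (1968), pp.~421--446.

\bibitem{Wong}
K.-T. Wong, \emph{The eigenvalue problem $\lambda Tx+Sx$}, J. Differential Equations 16 (1974), pp.~270--280.

\end{thebibliography}
\end{document}
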